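# Archimedean test vectors for Gan–Gross–Prasad pairs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct explicit test vectors for the basic Bessel and Fourier–Jacobi periods of real and complex classical groups, in every rank and for all irreducible representations. The vectors depend only on the minimal $K$-types, and are obtained from them by differential operators of the least possible order. For $GL(n)\times GL(n-1)$ and $GL(n)\times GL(n)$, their zeta integrals are nonzero constant multiples of the $L$-factors.

## Introduction

An archimedean zeta integral is an invariant linear form on a tensor product of $(\mathfrak g,K)$-modules. Most applications need a specific vector on which this form does not vanish. For class one representations, the spherical vector is the obvious candidate. In general the minimal $K$-types need not contain any vector fixed by the relevant compact group, and one has to leave them. Hirano, Ishii and Miyazaki [HIM] did this for $GL(3)\times GL(2)$, by applying differential operators to explicit Whittaker functions and evaluating the resulting Barnes integrals. Such computations grow quickly with the rank, and they do not apply to non-generic representations.

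We show that the vector can be found without evaluating any integral. Our setting is that of the basic pairs $G\supset G'$ of Gan, Gross and Prasad [GGP]. With $F=\mathbb R$ or $\mathbb C$, these are the following.

- **(B)** $GL(n+1,F)\supset GL(n,F)$, $\ O(n+1,\mathbb C)\supset O(n,\mathbb C)$, $\ O(p+1,q)\supset O(p,q)$ and $U(p+1,q)\supset U(p,q)$. Here we let $\omega$ be the trivial representation of $G'$.
- **(FJ)** $G=G'$ is $GL(n,F)$, $U(p,q)$ or $Sp(2n,F)$. Here $\omega$ is the Weil representation, and double covers are taken where necessary.

Let $\pi$ and $\pi'$ be irreducible Harish-Chandra modules of $G$ and $G'$. A *period* is a $(\mathfrak g',K')$-invariant linear form on $\pi\otimes\pi'\otimes\omega$. No continuity is assumed.

The article has two parts and an appendix. In Part 1 we describe minimal $K$-types as highest weights for a current algebra acting on the columns of Young diagrams. In Part 2 we attach to a $K$-type $\tau$ and a $K'$-type $\tau'$ an explicit vector $v_{\tau,\tau'}$. It is a product of one operator for each column, and its order $d(\tau,\tau')$ is a quadratic function of the column lengths (§3.2). Our main result is the following.

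**Theorem.** *Let $(G,G')$ be any of the above pairs, and let $\ell$ be a nonzero period on $\pi\otimes\pi'\otimes\omega$. Among the pairs $(\tau,\tau')$ of minimal types of $\pi$ and $\pi'$, exactly one minimizes $d(\tau,\tau')$. For this pair,*
$$\ell(v_{\tau,\tau'})\neq0,$$
*and $\ell$ vanishes on every vector obtained from $\tau\otimes\tau'$ by an operator of order less than $d(\tau,\tau')$.*

This answers, at the archimedean places, the question of test vectors that goes back to Gross and Prasad [GP]. In particular, the minimal types are themselves test vectors whenever the branching law of the compact groups allows it. In the appendix we deduce the identity $Z(s,W,W')=L(s,\pi\times\pi')$ expected in [HIM], together with its analogue for $GL(n)\times GL(n)$, posed as a problem in [HJ]. We do not decide when a period exists, and for the other groups we do not compute its value.

For general linear groups, test vectors were given by Stade [St1, St2] in the class one case, by Popa [Po] and in [HIM] in low rank, by Humphries [Hu] when one representation is spherical, and by Ishii and Miyazaki [IM] for certain principal series. Non-vanishing on the minimal types of cohomological representations is due to Sun [Su] for general linear groups, and was studied by Kobayashi and Speh [KS] for $O(n+1,1)$. The theorem also gives an elementary proof of the uniqueness of periods. That statement is not new: see [AG, SZ] for continuous periods. Harish-Chandra modules are treated in the recent preprint [M], which also studies interlacing discrete series of unitary groups.

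Our tools are skew Howe duality [Ho2], the Weyl modules of Chari and Pressley [CP], and the boson–fermion correspondence [KR]. Related actions on multiplicity spaces appear in [KN] and [CT].

# Part 1. Minimal $K$-types

## 1. Basic objects

### 1.1. Groups and algebras

We write $K$ for the complexification of a maximal compact subgroup of $G$, and $\mathfrak g=\mathfrak k\oplus\mathfrak p$ for the complexified Cartan decomposition.

Let $Q$ be a set with commuting involutions $x\mapsto x^*$ and $x\mapsto x^+$. Let $\mathbb V=\bigoplus_{x\in Q}V_x$ carry a nondegenerate bilinear form pairing $V_x$ with $V_{x^*}$. The form is skew for $Sp(2n,\mathbb C)$ and symmetric otherwise, and $Y^*$ denotes the adjoint of $Y$. For the data in the table below, $K$ is the group of isometries preserving every $V_x$, and
$$\mathfrak p=\{Y\in\operatorname{End}\mathbb V\mid YV_x\subset V_{x^+},\ Y^*=\eta Y\}.$$
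The bracket of $\mathfrak g$ is the commutator.

| $G$ | $Q$ | $0^+$ | $\eta$ | $K$ | $\Delta\supset\Delta_c$ (§1.3) |
|---|---|---|---|---|---|
| $GL(n,\mathbb R)$ | $0$ | $0$ | $1$ | $O(V_0)$ | $D_m=D_m$ |
| $GL(n,\mathbb C)$ | $0,0^*$ | $0$ | $1$ | $GL(V_0)$ | $A_{m-1}=A_{m-1}$ |
| $Sp(2n,\mathbb C)$ | $0$ | $0$ | $-1$ | $Sp(V_0)$ | $C_m=C_m$ |
| $O(n,\mathbb C)$ | $0$ | $0$ | $-1$ | $O(V_0)$ | $C_m\supset D_m$ |
| $O(p,q)$ | $0,1$ | $1$ | $1$ | $O(V_0)\times O(V_1)$ | $D_{2m}\supset D_m\times D_m$ |
| $U(p,q)$ | $0,1,0^*,1^*$ | $1$ | $1$ | $GL(V_0)\times GL(V_1)$ | $A_{2m-1}\supset A_{m-1}\times A_{m-1}$ |
| $Sp(2n,\mathbb R)$ | $0,0^*$ | $0^*$ | $1$ | $GL(V_0)$ | $D_m\supset A_{m-1}$ |

The involution $*$ is trivial when no starred index is listed. Let $\kappa\in\{1,2\}$ be the order of $+$, and let $x^{(r)}$ be the result of applying $+$ to $x$ a total of $r$ times. We put $n_x=\dim V_x$. In the last two rows we allow the double cover of $K$ defined by $\sqrt{\det}$.

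Taking dual bases of $\mathfrak p$ for the trace form, we define the generic matrix
$$X=\sum_aY_a\otimes Y^a\in S(\mathfrak p)\otimes\operatorname{End}\mathbb V .$$
We denote the symmetrization map $S(\mathfrak p)\to U(\mathfrak g)$ by $\operatorname{sym}$.

### 1.2. Representations of $K$

The factors of $K$ are indexed by $x=0$ or by $x=0,1$. A $K$-type $\tau$ has *column lengths* $a_{x,k}(\tau)$, defined factor by factor.

- For $O(V_x)$ or $Sp(V_x)$, they are the lengths of the columns $k=1,2,\dots$ of the Young diagram of $\tau$. For $O(V_x)$ we use Weyl's labelling. Thus $a_{x,1}+a_{x,2}\le n_x$, and tensoring with $\det$ replaces $a_{x,1}$ by $n_x-a_{x,1}$.
- For $GL(V_x)$ and highest weight $\mu$, we put $a_{x,k}=\#\{l\mid\mu_l\ge k\}$. Here $k$ runs over $\mathbb Z$, or over $\frac12+\mathbb Z$ if $\tau$ is genuine.

A *frame* is a set of columns $I=\{(x,k_x+l)\mid 1\le l\le m\}$ with $m\geq2$. We require that $k_x=0$ for orthogonal and symplectic factors, and that $\prod_x\det_x^{k_x}$ be a character of $K$. We put
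$$\mathcal S=\prod_x\det\nolimits_x^{k_x}\otimes\bigotimes_{(x,k)\in I}\textstyle\bigwedge V_x ,$$
and say that $\tau$ *fits* in $I$ if it occurs in $\mathcal S$. Finitely many $K$-types, all genuine or all non-genuine, always fit in a common frame.

Define $\gamma$ and $\Lambda(\tau)$ in the Euclidean space $\mathbb R^I$ by
$$\gamma_{x,k}=\frac{1-2k}4,\quad\frac{1-k}2,\quad-\frac{2k+1}4,\qquad\qquad
\Lambda(\tau)_{x,k}=a_{x,k}(\tau)-\frac{n_x}2+\gamma_{x,k}.$$
The three values of $\gamma_{x,k}$ refer to general linear, orthogonal and symplectic factors, respectively.

Let $\|\tau\|=|\mu+2\rho_K|$, where $\mu$ is a highest weight of $\tau$. The *minimal $K$-types* of a module are those of least norm [Vo].

**Lemma 1.1.** *Let $\phi(y)=(|y|-\frac14)^2$ if the factors of $K$ are orthogonal, and $\phi(y)=y^2$ otherwise. For the $K$-types which fit in $I$, we have*
$$\|\tau\|^2=\mathrm{const}-2\sum_{i\in I}\phi(\Lambda(\tau)_i).$$

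*Proof.* Both sides are unchanged by the twist with the determinant of an orthogonal factor. So we may assume $a_{x,1}\le n_x/2$ for such factors. Add a box to a column $(x,k)$ of length $a$. In the three cases, both sides increase by $2k+2n_x-4a-3$, by $2k+2n_x-4a-5$, and by $2k+2n_x-4a-1$, respectively. ∎

### 1.3. The current algebra

Let $\mathbb U=\bigoplus_{x\in Q}\mathbb U_x$ have a basis consisting of $u_i\in\mathbb U_x$ and $u_i^*\in\mathbb U_{x^*}$ for $i=(x,k)\in I$. We give it the form of the same symmetry as that of $\mathbb V$ for which $(u_i,u_{i'}^*)=\delta_{i,i'}$ and $(u_i,u_{i'})=(u_i^*,u_{i'}^*)=0$.

Then $\mathbf V=\bigoplus_x\mathbb U_x\otimes V_x$ is a quadratic space, and $\operatorname{End}\mathcal S$ is its Clifford algebra. The generators $\psi(u_i\otimes v)$ and $\psi(u_i^*\otimes v)$ act on the $i$-th column by exterior multiplication and by contraction. They satisfy $\{\psi(y),\psi(y')\}=(y,y')$. The spin representation is
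$$\operatorname{spin}(T)=\tfrac12\sum_a\psi(Ty_a)\psi(y^a),\qquad[\operatorname{spin}(T),\psi(y)]=\psi(Ty)\qquad(T\in\mathfrak{so}(\mathbf V)).$$
Here and below, dual bases satisfy $(y_a,y^b)=\delta_{a,b}$.

We define the graded Lie algebra
$$\mathfrak a=\bigoplus_{r\ge0}\mathfrak a^r,\qquad\mathfrak a^r=\{At^r\mid A\in\operatorname{End}\mathbb U,\ A\mathbb U_x\subset\mathbb U_{x^{(r)}},\ A^*=-\eta^rA\}.$$
The map $At^r\mapsto\operatorname{spin}(A\otimes X^r)$ is a homomorphism from $\mathfrak a$ to
$$\mathcal A=(S(\mathfrak p)\otimes\operatorname{End}\mathcal S)^K .$$

**Lemma 1.2.** *The algebra $\mathcal A$ is generated by $\mathfrak a$ and the elements $\operatorname{tr}X^r$.*

*Proof.* The module $S(\mathfrak p)\otimes\operatorname{End}\mathcal S$ is a quotient of a sum of tensor products of the $V_x$. By the first fundamental theorem of invariant theory, $\mathcal A$ is spanned by complete contractions.

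A contraction consists of closed chains of copies of $X$, and of open chains joining two Clifford generators. A closed chain is a partial trace $\operatorname{tr}(X^r|V_x)$, which is a multiple of $\operatorname{tr}X^r$. Modulo terms with fewer Clifford generators, an open chain comes from $\mathfrak a$, and the contraction is the product of its chains. The assertion follows by induction. ∎

Let $\mathfrak h\subset\mathfrak a^0$ be the diagonal subalgebra, and let $\epsilon_i$ be the weight of $u_i$. Then
$$\mathfrak a=\mathfrak h\oplus\mathfrak h^+\oplus\bigoplus_{\alpha\in\Delta}\mathfrak a_\alpha,$$
where $\mathfrak h^+$ is spanned by the diagonal elements of positive degree. We call the roots of $\mathfrak a^0$ *compact* and denote their set by $\Delta_c$. The systems $\Delta\supset\Delta_c$ are listed in the table, and their Weyl groups are denoted by $\mathsf W\supset\mathsf W_c$. When $\kappa=2$, the system $\Delta$ is simply laced, and $\Delta_c$ is the even part of a $\mathbb Z/2$-grading.

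We choose as positive compact roots the $\epsilon_{x,k}-\epsilon_{x,l}$ with $k<l$, and the compact roots of the form $-\epsilon_{x,k}-\epsilon_{x,l}$. Let $D$ be the corresponding open chamber of $\Delta_c$. It contains $\gamma$. Skew Howe duality [Ho2] states that
$$\mathcal S=\bigoplus_\tau\tau\otimes E_\tau, \tag{1.1}$$
where $E_\tau$ is the irreducible $\mathfrak a^0$-module of highest weight $\Lambda(\tau)-\gamma$. In particular $\Lambda(\tau)\in D$.

We write $\mathcal S[\Lambda]$ for the space of weight $\Lambda-\gamma$. If $\alpha$ is noncompact, then $\mathfrak a_\alpha$ has one basis vector in each odd degree, and the definitions give
$$\kappa|\alpha|^2=4,\qquad\langle\Lambda,\alpha^\vee\rangle\in\tfrac12\mathbb Z\quad\text{whenever }\mathcal S[\Lambda]\ne0. \tag{1.2}$$

## 2. Extremal $K$-types

Throughout this section, $\pi$ is an irreducible Harish-Chandra module, and all its minimal $K$-types fit in $I$. A *chamber* means a Weyl chamber of $\Delta$.

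### 2.1. Highest weights

Put
$$\mathcal P=\{\Lambda\mid\operatorname{Hom}_K(\mathcal S[\Lambda],\pi)\ne0\}.$$
The finite set $\mathcal P-\gamma$ is stable under $\mathsf W_c$.

For a $K$-type $\tau$ of $\pi$, the *$\tau$-filtration* of $\pi$ is $U_h(\mathfrak g)\pi(\tau)$ for $h\ge0$, where $\pi(\tau)$ is the whole isotypic component. Its graded module $M$ is an $(S(\mathfrak p),K)$-module generated in degree $0$, and $\tau$ occurs in no other degree. Hence
$$(\operatorname{tr}X^r)M=0\qquad(r\geq1). \tag{2.1}$$

The space $N=\operatorname{Hom}_K(\mathcal S,M)$ is a finite-dimensional graded right $\mathcal A$-module. It is the sum of the spaces $N[\Lambda]=\operatorname{Hom}_K(\mathcal S[\Lambda],M)$ for $\Lambda\in\mathcal P$. We have $N[\Lambda]\mathfrak a_\alpha\subset N[\Lambda-\alpha]$.

**Lemma 2.1.** *For each chamber $C$ there is a unique $\Lambda_C\in\mathcal P$ such that $\Lambda_C-\Lambda$ is a sum of $C$-positive roots for every $\Lambda\in\mathcal P$.*

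*If $C\subset D$, then $\Lambda_C=\Lambda(\tau_C)$ for a $K$-type $\tau_C$ of $\pi$. For the $\tau_C$-filtration, the space $N[\Lambda_C]\simeq\operatorname{Hom}_K(\tau_C,\pi)$ generates $N$ over $\mathfrak a$. It is killed by $\mathfrak h^+$ and by the $C$-negative root spaces.*

*Proof.* By the $\mathsf W_c$-symmetry, we may assume $C\subset D$. Choose $\Lambda\in\mathcal P$ with maximal scalar product against a fixed element of $C$. If $\tau$ occurs in $\pi$ and $\Lambda-\gamma$ is a weight of $E_\tau$, then it is the highest weight. By (1.1), exactly one $\tau$ contributes to $N[\Lambda]$, and $\Lambda=\Lambda(\tau)$.

Use the $\tau$-filtration. Then $N[\Lambda]$ lies in degree $0$, so $\mathfrak h^+$ kills it. The negative root spaces kill it by maximality.

The map $N[\Lambda]\otimes S(\mathfrak p)\otimes\mathcal S\to M$ is surjective, so $N=N[\Lambda]\mathcal A$. By Lemma 1.2 and (2.1), we have $N=N[\Lambda]U(\mathfrak a)$. The Poincaré–Birkhoff–Witt (PBW) theorem gives the assertion on $\mathcal P$. ∎

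For minimal $K$-types the next lemma goes back to Vogan [Vo]. The proof is Gelfand's trick.

**Lemma 2.2.** *The $K$-type $\tau_C$ has multiplicity one in $\pi$.*

*Proof.* Choose an isometry $\sigma$ of $\mathbb V$ with $\sigma^2=1$ and $\sigma V_x=V_{x^*}$. Then ${}^tY=\sigma Y^*\sigma$ defines an anti-automorphism of $(\mathfrak g,K)$. The forms $(v,\sigma v')$ on the $V_x$ induce a form on $\mathcal S$, for which the adjoint of $g\in K$ is ${}^tg$. Transposing both tensor factors thus gives an anti-automorphism of $\mathcal A$.

Let $\mathcal A_0\subset\mathcal A$ be the commutative subalgebra generated by $\mathfrak h$, $\mathfrak h^+$ and the traces. Up to traces, its generators are the derivations induced by the $X^r$ on single columns. Transposing both factors fixes $X$, so it fixes $\mathcal A_0$ pointwise.

Let $\pi^t$ be the $K$-finite dual of $\pi$, made into a module by means of ${}^t$. It has the same $K$-types as $\pi$. The spaces $H=\operatorname{Hom}_K(\mathcal S[\Lambda_C],\pi)$ and $H^t=\operatorname{Hom}_K(\mathcal S[\Lambda_C],\pi^t)$ are dual to each other.

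For $b=\sum p_l\otimes b_l\in\mathcal A$ and a $K$-map $\varphi$ from $\mathcal S$ to any Harish-Chandra module, put
$$\varphi\hat b=\sum\operatorname{sym}(p_l)\circ\varphi\circ b_l .$$
By PBW, we have $\hat b_1\hat b_2=\widehat{b_1b_2}+\hat b'$, where $b'\in\mathcal A$ has lower degree and does not depend on the module.

Let $T(b)$ be the compression of $\hat b$ to $H\oplus H^t$. These operators form an algebra, because $\mathcal A$ contains the projection onto $\mathcal S[\Lambda_C]$. This algebra acts irreducibly on $H$, because $\pi=\operatorname{sym}(S(\mathfrak p))\varphi(\mathcal S)$ for every nonzero $\varphi\in H$.

By Lemma 1.2 and PBW, every $b\in\mathcal A$ lies in $\mathcal A_0+\sum\mathfrak a_{-\alpha}\mathcal A+\sum\mathcal A\mathfrak a_\alpha$, where $\alpha$ runs over the $C$-positive roots. An operator beginning with $\mathfrak a_{-\alpha}$ or ending with $\mathfrak a_\alpha$ has zero compression, since $\Lambda_C+\alpha\notin\mathcal P$. Induction on the degree gives $T(\mathcal A)=T(\mathcal A_0)$.

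For $b\in\mathcal A_0$, the actions of $T(b)$ on $H$ and $H^t$ are transposes of each other. Given $b_1,b_2\in\mathcal A_0$, write $T(b_1)T(b_2)=T(b_3)$ with $b_3\in\mathcal A_0$. Transposing this identity on $H^t$ gives $T(b_2)T(b_1)=T(b_3)$ on $H$. So a commutative algebra acts irreducibly on $H$, and $\dim H=1$. ∎

We denote a generator of $N[\Lambda_C]$ by $w$.

### 2.2. Crossing a wall

We call a root $\alpha$ a *wall root* if $\alpha^\perp$ meets $D$. Equivalently, $\alpha$ is noncompact and simple for some chamber $C\subset D$. In that case $s_\alpha C\subset D$, and Lemma 2.1 gives
$$\Lambda_{s_\alpha C}=\Lambda_C-l\alpha\qquad\text{with }l\in\mathbb Z_{\ge0}.$$
We put
$$z(\alpha)=\langle\Lambda_C,\alpha^\vee\rangle-l=\tfrac12\langle\Lambda_C+\Lambda_{s_\alpha C},\alpha^\vee\rangle\in\tfrac12\mathbb Z. \tag{2.2}$$

This number does not depend on $C$. Indeed, no compact root vanishes on $D$. So any other root hyperplane meeting the convex set $\alpha^\perp\cap D$ belongs to a root orthogonal to $\alpha$, and crossing it does not change (2.2). Clearly $z(-\alpha)=-z(\alpha)$.

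Let $\Sigma=\{\alpha\}$. When $\kappa=2$, we also allow $\Sigma=\{\alpha,\delta\}$, where $\delta$ is a compact $C$-simple root not orthogonal to $\alpha$. Let $\mathfrak s=\mathfrak{sl}_2$ or $\mathfrak{sl}_3$ have the simple roots $\Sigma$, with root vectors $Y_\beta$. Let $\mathfrak l\subset\mathfrak a$ be generated by $\mathfrak a_{\pm\beta}$ and $\beta^\vee$ for $\beta\in\Sigma$.

For $Y\in\mathfrak s$ of weight $\beta$, let $\varepsilon\in\{0,\pm1\}$ be the coefficient of $\alpha$ in $\beta$. The rule $Yt^r\mapsto Y\zeta^{(r-\varepsilon)/2}$ identifies
$$\mathfrak l\simeq\mathfrak q\oplus\zeta\mathfrak s[\zeta]\subset\mathfrak s[\zeta],$$
where $\mathfrak q$ is the parabolic subalgebra defined by $\varepsilon\ge0$.

**Lemma 2.3.** *Use the $\tau_C$-filtration. Define a dominant weight $\nu$ of $\mathfrak s$ by $\nu(\alpha^\vee)=l$ and $\nu(\delta^\vee)=\langle\Lambda_C-\gamma,\delta^\vee\rangle$. Twist $wU(\mathfrak l)$ by the character of $\mathfrak q$ which gives $w$ the weight $\nu$.*

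*The result is a quotient, over $\mathfrak l$, of an $\mathfrak s[\zeta]$-module which is a sum of finite-dimensional $\mathfrak s$-modules and has all its weights $\le\nu$.*

*Proof.* Write $\mathfrak s=\mathfrak n^-\oplus\mathfrak t\oplus\mathfrak n^+$. Let $L$ be the right $\mathfrak s[\zeta]$-module induced from a vector $1$ of weight $\nu$ which is killed by $\mathfrak n^-[\zeta]$ and $\zeta\mathfrak t[\zeta]$. Since $\mathfrak n^+[\zeta]\subset\mathfrak l$, the module $L$ is also the corresponding induced module of $\mathfrak l$. Hence it maps onto the twist of $wU(\mathfrak l)$.

The vectors $1\cdot Y_\beta^{\nu(\beta^\vee)+1}$ for $\beta\in\Sigma$ lie in the kernel. For $\beta=\alpha$, this holds because $\Lambda_{s_\alpha C}-\alpha\notin\mathcal P$. For $\beta=\delta$, it holds because $N$ is a finite-dimensional $\mathfrak a^0$-module.

These vectors are killed by $\mathfrak n^-$, and $\mathfrak s[\zeta]=\mathfrak n^-+\mathfrak l$. So they generate the same submodule over $\mathfrak l$ as over $\mathfrak s[\zeta]$. The quotient of $L$ by this submodule is generated by a finite-dimensional $\mathfrak s$-module, and therefore has the stated properties. ∎

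**Lemma 2.4.** *Assume $\kappa=2$. Let $\delta$ be a simple root of $\Delta_c$, and let $\alpha$ and $\alpha+\delta$ be wall roots. Then $z(\alpha+\delta)\ge z(\alpha)$.*

*Proof.* Take points of $D$ on $\alpha^\perp$ and on $(\alpha+\delta)^\perp$, and project them orthogonally to $\delta^\perp$. The images lie in the interior of the facet $\overline D\cap\delta^\perp$, and $\alpha$ has opposite signs on them. So this interior contains a point at which exactly $\pm\alpha$, $\pm\delta$ and $\pm(\alpha+\delta)$ vanish.

Three chambers in $D$ are adjacent to this point. For the first, $C$, both $\alpha$ and $\delta$ are simple. The other two are reached by crossing $\alpha^\perp$ and then $(\alpha+\delta)^\perp$. The three corresponding weights are
$$\Lambda_C,\qquad\Lambda_C-l\alpha,\qquad\Lambda_C-l\alpha-l_1(\alpha+\delta).$$

Since $\alpha$ and $\delta$ are simple, the last weight occurs in $wU(\mathfrak l)$. By the Weyl symmetry of $\mathfrak s$, all weights of the module in Lemma 2.3 are at least $\nu-(l+\nu(\delta^\vee))(\alpha+\delta)$. Hence $l_1\le\nu(\delta^\vee)\le\langle\Lambda_C,\delta^\vee\rangle$, and
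$$z(\alpha+\delta)=z(\alpha)+\langle\Lambda_C,\delta^\vee\rangle-l_1\geq z(\alpha).\qquad∎$$

### 2.3. A criterion for minimality

**Proposition 2.5.** *Let $C\subset D$, and assume $z(\alpha)\ge0$ for every noncompact $C$-simple root $\alpha$. Then $\Lambda_C\in\overline C$, and $\tau_C$ is a minimal $K$-type of $\pi$. Every minimal $K$-type $\tau$ of $\pi$ satisfies $\Lambda(\tau)\in\mathsf W\Lambda_C$.*

*Proof.* The first assertion follows from (2.2) and $\Lambda_C\in D$.

We claim that $z(\alpha)\ge0$ for every $C$-positive wall root $\alpha$. If $\kappa=1$, such a root is simple. Let $\kappa=2$, and suppose $\alpha$ is not simple. Then it is a sum of two positive roots, one of which is compact.

Choose a compact positive root $\delta$ of least height such that $\alpha-\delta$ is a positive root. Suppose $\delta=\delta_1+\delta_2$ with $\delta_1,\delta_2$ compact and positive. Then one of them, say $\delta_1$, pairs to $1$ with $\alpha$. So $\alpha-\delta_1$ is a positive root, contrary to the choice of $\delta$. Hence $\delta$ is simple in $\Delta_c$.

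The root $\alpha-\delta$ is positive on $C$ and negative on $\alpha^\perp\cap D$, so it is a wall root. The claim now follows from Lemma 2.4 by induction on the height.

Join $C$ to any chamber in $D$ by a minimal gallery, which stays in $D$. Each step replaces a weight $\Lambda$ by $\Lambda-l\alpha$, where $\alpha$ is a $C$-positive wall root and $\langle\Lambda,\alpha^\vee\rangle=z(\alpha)+l\ge l$. The new weight thus lies on the segment from $\Lambda$ to $s_\alpha\Lambda$. Hence $\Lambda_{C_1}\in\operatorname{conv}(\mathsf W\Lambda_C)$ for all $C_1\subset D$.

For $g\in\mathsf W_c$, we have
$$\Lambda_{gC_1}=g(\Lambda_{C_1}-\gamma)+\gamma\in\operatorname{conv}(\mathsf W_c\Lambda_{C_1}),$$
since $\Lambda_{C_1}-\gamma$ and $\gamma$ both lie in $\overline D$. These weights include all vertices of $\operatorname{conv}\mathcal P$. Therefore
$$\mathcal P\subset\operatorname{conv}(\mathsf W\Lambda_C). \tag{2.3}$$

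If $\phi(y)=y^2$, the remaining assertions follow from (2.3), Lemma 1.1 and strict convexity.

In the orthogonal cases all coordinates lie in $\frac12\mathbb Z$, and on this set
$$\phi(y)=\tfrac1{16}+\sum_{h\ge1}\max(|y|-\tfrac h2,0).$$
Each summand is even and convex, so $\tau_C$ is minimal by (2.3).

If $\tau$ is also minimal, equality holds for each $h$ separately. Thus $\Lambda(\tau)$ and $\Lambda_C$ have equally many coordinates of each absolute value $\ge1$. They also have equally many non-integral coordinates, since their difference is in $\mathbb Z^I$. Hence $|\Lambda(\tau)|=|\Lambda_C|$, and (2.3) gives $\Lambda(\tau)\in\mathsf W\Lambda_C$. ∎

**Remark 2.6.** This section applies, with the same proofs, to the left module $(M\otimes\mathcal S)^K$ in place of $N$. A $K$-type $\tau$ is then recorded by $\Lambda(\tau^*)$. The space $\mathfrak a_\alpha$ raises weights by $\alpha$, and the generator is killed by the $C$-positive root spaces.

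# Part 2. Test vectors

## 3. Preliminaries

### 3.1. The pairs

Objects attached to $G'$ carry a prime.

In case (B), we have $V_0=V_0'\oplus\mathbb Ce$, and $V_1=V_1'$ if $1\in Q$. If $0^*=0$, we normalize $(e,e)=1$ and put $\mathbf e=e$. Otherwise we put $\mathbf e=e+e^*$, where $e^*\in V_{0^*}$ kills $V_0'$ and $(e,e^*)=1$. We set $R=S(\mathfrak p)$ and $\chi=1$.

In case (FJ), we use the Fock model $\omega=\mathbb C[\mathbb B]\otimes\chi$ [Ho1]. The space $\mathbb B\subset\mathbb V$ and the character $\chi=\prod\det_x^{\chi_x}$ are as follows.

| $G$ | $GL(n,\mathbb R)$, $Sp(2n,\mathbb C)$ | $GL(n,\mathbb C)$ | $Sp(2n,\mathbb R)$ | $U(p,q)$ |
|---|---|---|---|---|
| $\mathbb B$ | $V_0$ | $V_0\oplus V_{0^*}$ | $V_0$ | $V_0\oplus V_{1^*}$ |
| $\chi$ | $1$ | $1$ | $\det_0^{-1/2}$ | $\det_0^{-1/2}\det_1^{1/2}$ |

The contragredient Weil representation is covered by interchanging $V_x$ and $V_{x^*}$.

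Let $\mathbf b\in\mathbb C[\mathbb B]\otimes\mathbb B$ be the generic vector, and give its coordinates degree $\frac12$. Up to terms lowering the degree, $Y\in\mathfrak p$ acts on $\omega$ as multiplication by a fixed nonzero multiple of $(Y\mathbf b,\mathbf b)$. We set $R=S(\mathfrak p)\otimes\mathbb C[\mathbb B]$.

In both cases, the diagonal action on $\operatorname{gr}\pi\otimes\operatorname{gr}\omega$ gives a homomorphism $S(\mathfrak p')\to R$. We use it to regard $X'$ as a matrix over $R$. Subscripts will denote components in the $V_x$. After rescaling $\mathbf b$, we have, for $v\in V_x$,
$$\begin{aligned}
&\text{(B)}&&X'=(1-B)X(1-B),&&Bv=(v,\mathbf e)\,\mathbf e_x,\\
&\text{(FJ)}&&X'=X-B,&&Bv=(v,\mathbf b)\,\mathbf b_{x^+}.
\end{aligned} \tag{3.1}$$
In case (B), the power $X'^0$ means $1-B$.

Define vectors $e^j\in R\otimes\mathbb V$ of degree $j$, and numbers $j_x$, by
$$\begin{aligned}
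&\text{(B)}&&e^r=X^r\mathbf e,&&j_0=0,\quad j_1=1,\\
&\text{(FJ)}&&e^{r+1/2}=X^r\mathbf b,&&j_0=\tfrac12,\quad j_1=\tfrac32,
\end{aligned}$$
where $r\in\mathbb Z_{\ge0}$. Put $J_x=j_x+\kappa\mathbb Z$ and $J_{x^*}=-J_x$. Then $J_{x^+}=J_x+1$, and $e_x^j=0$ unless $j\in J_x$.

### 3.2. The aim of Part 2

Let $\tau$ be a $K$-type and $\tau'$ a $K'$-type. If there is a double cover, we assume that its kernel acts trivially on $\tau\otimes\tau'\otimes\chi$. This is necessary for a nonzero period. Put
$$a_{x,k}=a_{x,k}(\tau),\qquad a'_{x,k}=a_{x,k}((\tau'\otimes\chi)^*),\qquad c_{x,k}=a_{x,k}-a'_{x,k}.$$

For $c\in\mathbb Z$, define an operator $D_{x,c}\colon\bigwedge V_x'\to R\otimes\bigwedge V_x$ as follows.

- If $c\ge0$, it is exterior multiplication by the $c$ vectors $e_x^{j_x},\,e_x^{j_x+\kappa},\,e_x^{j_x+2\kappa},\dots$.
- If $c<0$, it is contraction with the $|c|$ vectors $e_{x^*}^{\kappa-j_x},\,e_{x^*}^{2\kappa-j_x},\dots$.

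Take a frame in which $\tau$ and $(\tau'\otimes\chi)^*$ fit. Omitting the common twist by determinants, we form the composite
$$(\tau'\otimes\chi)^*\hookrightarrow\bigotimes_{I}\textstyle\bigwedge^{a'_{x,k}}V_x'\ \xrightarrow{\ \otimes D_{x,c_{x,k}}\ }\ \displaystyle R\otimes\bigotimes_I\textstyle\bigwedge^{a_{x,k}}V_x\twoheadrightarrow R\otimes\tau .$$
By (1.1), the outer maps are unique up to scalars. The composite is an element $\bar v_{\tau,\tau'}$ of $(R\otimes\tau\otimes\tau'\otimes\chi)^{K'}$, homogeneous of degree
$$d(\tau,\tau')=d(c)=\sum_{x,k}\Bigl(j_xc_{x,k}+\frac\kappa2\,c_{x,k}(c_{x,k}-1)\Bigr). \tag{3.2}$$
Enlarging the frame changes neither this degree nor the line spanned by $\bar v_{\tau,\tau'}$.

Suppose $\tau$ and $\tau'$ occur once in $\pi$ and $\pi'$. Applying $\operatorname{sym}$ to the factor $S(\mathfrak p)$, we obtain
$$v_{\tau,\tau'}\in\Pi=\pi\otimes\pi'\otimes\omega .$$
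Let $F_h\Pi$, for $h\in\frac12\mathbb Z$, be the tensor product of the $\tau$-filtration, the $\tau'$-filtration and the degree filtration of $\omega$. A *graded period* is a $K'$-invariant linear form on $\operatorname{gr}\Pi$ which vanishes on $\mathfrak p'\operatorname{gr}\Pi$.

**Examples.** For $GL(3,\mathbb R)\supset GL(2,\mathbb R)$, take $\tau$ trivial and $\tau'=\det$. Then $c_{0,1}=-2$ and $\bar v_{\tau,\tau'}=\det(e,Xe,X^2e)$. Its order is $3$, as is that of the operator used for this case in [HIM].

For $U(p+1,q)\supset U(p,q)$ and $O(p+1,q)\supset O(p,q)$, formula (3.2) reads
$$d(\tau,\tau')=\sum_kc_{0,k}(c_{0,k}-1)+\sum_kc_{1,k}^2 .$$

**Theorem 3.1.** *Let $\pi$ and $\pi'$ be irreducible, and assume that $\Pi$ has a nonzero period.*

1. *Exactly one pair $(\tau,\tau')$ of minimal types of $\pi$ and $\pi'$ minimizes $d(\tau,\tau')$. Both of its members occur with multiplicity one.*
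2. *For this pair, a graded period which vanishes on the image of $\bar v_{\tau,\tau'}$ is zero.*
3. *Every nonzero period $\ell$ satisfies $\ell(v_{\tau,\tau'})\ne0$, and $\ell(F_h\Pi)=0$ for $h<d(\tau,\tau')$.*

**Corollary 3.2.** *The space of periods on $\Pi$ has dimension at most one. If some pair of minimal types satisfies $(\tau\otimes\tau'\otimes\chi)^{K'}\ne0$, then every nonzero period is nonzero on $\tau\otimes\tau'\otimes\chi$.*

*Proof.* The vector in Theorem 3.1 does not depend on $\ell$, which gives the first assertion.

By the classical branching rules, the hypothesis of the second assertion means $c_{0,k}\in\{0,1\}$ and $c_{1,k}=0$ in case (B), and $c=0$ in case (FJ). Hence $d(\tau,\tau')=0$, which is the least possible value. ∎

We will apply Remark 2.6 to $\pi'$ with the module $\chi\otimes\mathcal S'$. Its frame is identified with $I$ by the shift $k\mapsto k+\chi_x$. Let $\Lambda'(\tau')\in\mathbb R^I$ be the resulting weight of $\tau'^*$.

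For $c\in\mathbb Z^I$, put $\bar c_{x,k}=c_{x,k}-\frac12+j_x/\kappa$. Inspection of the cases gives $-\frac12+j_x/\kappa=\frac12(\chi_x-n_x+n_x')$. Hence
$$\Lambda(\tau)-\Lambda'(\tau')=\bar c,\qquad d(c)=\frac\kappa2|\bar c|^2+\mathrm{const},\qquad\langle\bar c,\alpha^\vee\rangle\in\tfrac12+\mathbb Z\quad(\alpha\in\Delta\setminus\Delta_c). \tag{3.3}$$

### 3.3. The fermionic Fock space

Consider Clifford generators $\theta^j(u)$, for $u\in\mathbb U_x$ and $j\in J_x$, with the relations
$$\{\theta^j(u),\theta^{j'}(u')\}=\eta^{\lfloor j'\rfloor}(u,u')\,\delta_{j+j',0}.$$
The right side is symmetric in every case. Let $\mathcal F$ be the irreducible module generated by a vector $\mathbf 1$ which is killed by all $\theta^j(u)$ with $j<0$ and by all $\theta^0(u_i^*)$. We give $\theta^j$ the degree $j$.

The algebra $\mathfrak a$ acts on $\mathcal F$ by the usual currents
$$At^r\mapsto\frac12\sum_a\sum_{j+j'=r}\eta^{\lfloor j'\rfloor}\theta^j(Ay_a)\,\theta^{j'}(y^a), \tag{3.4}$$
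where $y_a$ runs over the basis of $\mathbb U$. When $r=0$, a term $\theta^j\theta^{j'}$ with $j<0$ is read as $-\theta^{j'}\theta^j$. We have
$$[At^r,\theta^j(u)]=\theta^{j+r}(Au).$$
No central extension occurs, since $r\ge0$.

Let $\theta^j(u_i)$ have charge $\epsilon_i$, and let $\theta^j(u_i^*)$ have charge $-\epsilon_i$. Then $\mathcal F=\bigoplus_{c\in\mathbb Z^I}\mathcal F_c$. The lowest degree in $\mathcal F_c$ is $d(c)$. It is attained on a single line $\mathbb Cf_c$, where $f_c$ is the product of the generators with the exponents used in the $D_{x,c_{x,k}}$.

On each column, $\mathfrak h^+$ acts by the creation operators of the Heisenberg algebra of one charged fermion. The boson–fermion correspondence [KR, Lecture 5] says that these generate each charge sector from its lowest vector. That is,
$$\mathcal F_c=U(\mathfrak h^+)f_c . \tag{3.5}$$

**Lemma 3.3.** *Let $\alpha$ be a noncompact root. Each coset of $\mathbb Z\alpha$ in $\mathbb Z^I$ contains a unique $c$ for which $n_0:=\langle\bar c,\alpha^\vee\rangle$ is $\pm\frac12$. For this $c$, the following hold.*

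1. *The vector $f_c$ generates $\bigoplus_{l\in\mathbb Z}\mathcal F_{c+l\alpha}$ under $\mathfrak h^+$ and $\mathfrak a_{\pm\alpha}$.*
2. *If $\xi\in\mathfrak a_\alpha$ has degree $1$, then $\xi^{3/2-n_0}f_c=0$.*

*Proof.* The existence and uniqueness of $c$ follow from (3.3). For $c_1$ in the coset, put $n=\langle\bar c_1,\alpha^\vee\rangle$. By (1.2) and (3.3), we have $d(c_1)=n^2/2+\mathrm{const}$.

If $n\ge-\frac12$, then $r=d(c_1+\alpha)-d(c_1)=2n+2$ is a positive odd integer. The vector $f_{c_1+\alpha}$ is obtained from $f_{c_1}$ by a unique pair of Clifford generators. This pair has a nonzero coefficient in (3.4) for the basis vector of $\mathfrak a_\alpha$ of degree $r$. So $f_{c_1+\alpha}\in\mathfrak a_\alpha f_{c_1}$. The same holds for $-\alpha$, and (1) follows from (3.5).

For (2), put $l=\frac32-n_0\in\{1,2\}$. Then $\xi^lf_c$ has degree $d(c)+l$, whereas $d(c+l\alpha)=d(c)+3l$. ∎

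### 3.4. Invariants of $K'$

Let $\mathfrak m\subset R$ be the ideal generated by $\operatorname{tr}X^r$ and $\operatorname{tr}X'^r$ for $r\ge1$.

**Lemma 3.4.** *Modulo $\mathfrak m$, we have $(e_x^j,e_{x^*}^{j'})\equiv0$ unless $j=j'=0$. For $v\in V_x$ and $r\geq0$, we have*
$$X^rv-X'^rv\equiv\sum_{j+j'=r,\ \ j,j'\ge0}\eta^{\lfloor j'\rfloor}(v,e^{j'})\,e^j_{x^{(r)}} . \tag{3.6}$$

*Proof.* For $r\geq1$, put $\sigma_r=\operatorname{tr}(BX^r)$ in case (B), and $\sigma_r=\operatorname{tr}(BX^{r-1})$ in case (FJ). Since $X^*=\eta X$, each $(e_x^j,e_{x^*}^{j'})$ with $j+j'=r$ is a constant multiple of $\sigma_r$.

By (3.1), $\operatorname{tr}X'^r$ equals $\operatorname{tr}((1-B)X)^r$ or $\operatorname{tr}(X-B)^r$. Expanding in $B$, we obtain
$$\operatorname{tr}X^r-\operatorname{tr}X'^r\in r\sigma_r+(\sigma_1,\dots,\sigma_{r-1}).$$
By induction, all $\sigma_r$ lie in $\mathfrak m$.

Now expand $X'^r$ itself. The terms containing $B$ at least twice vanish modulo $\mathfrak m$, and the terms linear in $B$ give (3.6). ∎

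Put
$$\mathcal B=\bigl((R/\mathfrak m)\otimes\operatorname{Hom}(\mathcal S',\mathcal S)\bigr)^{K'} .$$
The algebra $\mathfrak a$ acts on $\mathcal B$ from the left through $\mathcal A$, and from the right through $\mathcal A'$. Let $\iota\in\mathcal B$ be the inclusion. For $u\in\mathbb U_x$, we put $\psi^j(u)=\psi(u\otimes e_x^j)$.

**Proposition 3.5.** *There is a linear map $\Theta\colon\mathcal F\to\mathcal B$ with $\Theta(\mathbf 1)=\iota$ and $\Theta(\theta^j(u)f)=\psi^j(u)\Theta(f)$ for $j\ge0$. It satisfies*
$$\xi\,\Theta(f)=\Theta(\xi f)+\Theta(f)\,\xi\quad(\xi\in\mathfrak a),\qquad\mathcal B=U(\mathfrak a)\,\Theta(\mathcal F). \tag{3.7}$$

*Proof.* By Lemma 3.4, the $\psi^j(u)$ satisfy the same anticommutation relations as the $\theta^j(u)$ with $j\geq0$. Moreover $\psi^0(u_i^*)\iota=0$. So $\Theta$ exists.

Let $\xi=At^r$. By (3.6) and (3.4),
$$\xi\iota-\iota\xi=\operatorname{spin}\bigl(A\otimes(X^r-X'^r)\bigr)\iota
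=\frac12\sum_a\sum_{\substack{j+j'=r\\ j,j'\ge0}}\eta^{\lfloor j'\rfloor}\psi^j(Ay_a)\psi^{j'}(y^a)\iota=\Theta(\xi\mathbf 1).$$
This is the first identity for $f=\mathbf 1$. The general case follows from $[\xi,\psi^j(u)]=\psi^{j+r}(Au)$.

For the second identity, we argue as in Lemma 1.2, now with the group $K'$. In case (B), a contraction over $V_0'$ is a contraction over $V_0$ with $1-B$ inserted. In case (FJ), there are additional copies of $\mathbf b$.

So the only new chains are those ending in $\mathbf e$ or $\mathbf b$. A chain with two such ends is a constant modulo $\mathfrak m$. A chain with one such end is some $\psi^j(u)$. By the commutation relation above, the elements of $\mathfrak a$ can be moved to the left of all the $\psi^j(u)$. ∎

## 4. The calculation of the periods

Fix a frame in which $\tau$ and $(\tau'\otimes\chi)^*$ fit, for all minimal types $\tau$ of $\pi$ and $\tau'$ of $\pi'$. Section 2 provides $\Lambda_C$, $\tau_C$ and $z$ for $\pi$, and $\Lambda_C'$, $\tau_C'$ and $z'$ for $\pi'$.

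### 4.1. A trilinear form

Let $C_1,C_2\subset D$ be chambers. Filter $\pi$ by $\tau_{C_1}$ and $\pi'$ by $\tau'_{C_2}$. We have the cyclic modules
$$N=\operatorname{Hom}_K(\mathcal S,M)=wU(\mathfrak a),\qquad N'=(M'\otimes\chi\otimes\mathcal S')^{K'}=U(\mathfrak a)w' .$$
In defining the action on $N'$, we let $\mathfrak p'$ act on $M'$ with the opposite sign.

Let $\ell$ be a nonzero period, and let $h$ be the least index with $\ell(F_h\Pi)\ne0$. Then $\ell$ induces a linear form on $\operatorname{gr}_h\Pi$. Its extension by zero is a nonzero graded period, which we call the *leading term* of $\ell$.

Let $\lambda$ be any graded period. For $y\in N$, $y'\in N'$ and $b\in R\otimes\operatorname{Hom}(\mathcal S',\mathcal S)$, apply first $b$ and then $y$ to the factor $\mathcal S'$ of $y'$. This gives an element $yby'\in\operatorname{gr}\Pi$.

The number $\lambda(yby')$ is balanced for $\mathcal A$ on the left. It is balanced for $\mathcal A'$ on the right, because $\lambda$ kills $\mathfrak p'\operatorname{gr}\Pi$. By (2.1) for $M$ and $M'$, it depends only on $b$ modulo $\mathfrak m$. We define
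$$\Phi(y,f,y')=\lambda(y\,\Theta(f)\,y').$$

**Lemma 4.1.** *For $\xi\in\mathfrak a$, we have*
$$\Phi(y\xi,f,y')=\Phi(y,\xi f,y')+\Phi(y,f,\xi y'). \tag{4.1}$$
*The form $\Phi$ vanishes on $N[\Lambda]\times\mathcal F_c\times N'[\Lambda']$ unless $\bar c=\Lambda-\Lambda'$. If $\lambda\ne0$, then $\Phi(N,\mathcal F,w')\ne0$.*

*Proof.* The identity (4.1) follows from (3.7). The second assertion holds because $\Theta(\mathcal F_c)$ changes the exterior degrees of the columns by $c$.

Assume $\lambda\ne0$. Since $M'=S(\mathfrak p')\tau'_{C_2}$, the form $\lambda$ is nonzero on $M\otimes\tau'_{C_2}\otimes\operatorname{gr}\omega$. This space is the image of the $K'$-map $b\mapsto wbw'$. So $\lambda(wbw')\ne0$ for some $K'$-invariant $b$. The second identity in (3.7) completes the proof. ∎

### 4.2. The calculation for one chamber

**Proposition 4.2.** *Let $C\subset D$, and put $\tau=\tau_C$ and $\tau'=\tau_C'$. Then assertions (2) and (3) of Theorem 3.1 hold for $(\tau,\tau')$.*

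*Proof.* Take $C_1=C_2=C$, and let $\lambda\ne0$. The $C$-positive root spaces generate $N$ from $w$, and they kill $w'$. Hence Lemma 4.1 gives $\Phi(w,\mathcal F_c,w')\ne0$, where $\bar c=\Lambda_C-\Lambda_C'$.

Since $\mathfrak h^+$ kills both $w$ and $w'$, the identities (4.1) and (3.5) give $\Phi(w,f_c,w')\ne0$. By construction, $w\,\Theta(f_c)\,w'$ is a nonzero multiple of the image of $\bar v_{\tau,\tau'}$. This proves (2).

Apply (2) to the leading term of $\ell$. It follows that this term has degree $d(\tau,\tau')$, and that $\ell(v_{\tau,\tau'})\ne0$. ∎

It remains to find a chamber for which $\tau_C$ and $\tau_C'$ are both minimal.

### 4.3. The calculation for adjacent chambers

**Proposition 4.3.** *If $\Pi$ has a nonzero period, then $z(\alpha)-z'(\alpha)=\pm\frac12$ for every wall root $\alpha$.*

*Proof.* By (2.2) and (3.3), the difference lies in $\frac12+\mathbb Z$. It changes sign with $\alpha$, so it suffices to show $z(\alpha)-z'(\alpha)<\frac32$.

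Let $\alpha$ be simple for $C\subset D$. Apply §4.1 with $C_1=C$ and $C_2=s_\alpha C$, taking for $\lambda$ the leading term of the period. Put
$$L=wU(\mathfrak a_\alpha),\qquad L'=U(\mathfrak a_\alpha)w' .$$
Both spaces are stable under $\mathfrak h$, $\mathfrak h^+$ and $\mathfrak a_{\pm\alpha}$, since $\mathfrak a_{-\alpha}$ and $\mathfrak h^+$ kill $w$ and $w'$.

Let $\mathfrak u$ be the sum of the root spaces which are positive for both chambers. Then $N=L\,U(\mathfrak u)$ and $\mathfrak uw'=0$. By Lemma 4.1, we obtain $\Phi(L,\mathcal F,L')\ne0$.

Only the charges in one coset of $\mathbb Z\alpha$ contribute. Take $c$ and $n_0$ for this coset as in Lemma 3.3. Part (1) of that lemma and (4.1) show that
$$\Phi_0(y\otimes y')=\Phi(y,f_c,y')$$
is a nonzero form on $L\otimes L'$.

Let $\xi\in\mathfrak a_\alpha$ be nonzero of degree $1$, and put $T(y\otimes y')=y\xi\otimes y'-y\otimes\xi y'$. By (4.1) and Lemma 3.3 (2),
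$$\Phi_0\circ T^l=0,\qquad l=\tfrac32-n_0 . \tag{4.2}$$

Now apply Lemma 2.3, in rank one, to $L$ and $L'$. It exhibits $L\otimes L'$ as a graded quotient of a sum of finite-dimensional $\mathfrak{sl}_2$-modules, with $T$ induced by the lowering operator. By (2.2), the $\mathfrak{sl}_2$-weights of $L[\Lambda]$ and $L'[\Lambda']$ are
$$\langle\Lambda,\alpha^\vee\rangle-z(\alpha)\qquad\text{and}\qquad z'(\alpha)-\langle\Lambda',\alpha^\vee\rangle .$$
Thus $\Phi_0$ is supported in the weight $n_0-z(\alpha)+z'(\alpha)$.

The operator $T^l$ maps onto every weight space of weight at most $-l$. So (4.2) forces $n_0-z(\alpha)+z'(\alpha)>-l$, which is the required inequality. ∎

### 4.4. Proof of Theorem 3.1

Let $\rho_C^\vee$ be half the sum of the $C$-positive coroots. Choose $C\subset D$ maximizing $\langle\Lambda_C+\Lambda_C',\rho_C^\vee\rangle$.

Let $\alpha$ be a noncompact $C$-simple root. Passing from $C$ to $s_\alpha C$ decreases this quantity by $z(\alpha)+z'(\alpha)$, so $z(\alpha)+z'(\alpha)\ge0$. The two summands lie in $\frac12\mathbb Z$, and by Proposition 4.3 they differ by $\frac12$. Hence both are non-negative.

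By Proposition 2.5, the types $\tau=\tau_C$ and $\tau'=\tau_C'$ are both minimal, and $\Lambda_C,\Lambda_C'\in\overline C$. In view of Lemma 2.2 and Proposition 4.2, it only remains to show that $(\tau,\tau')$ is the unique minimizer of $d$.

Let $(\tau_1,\tau_1')$ be any pair of minimal types. By Proposition 2.5, its weights satisfy $\Lambda_1\in\mathsf W\Lambda_C$ and $\Lambda_1'\in\mathsf W\Lambda_C'$. The distance between two Weyl group orbits is attained exactly at the pairs lying in a common closed chamber. So (3.3) gives $d(\tau_1,\tau_1')\ge d(\tau,\tau')$, with equality only if
$$(\Lambda_1,\Lambda_1')=(g\Lambda_C,g\Lambda_C')\qquad\text{for some }g\in\mathsf W .$$

Assume equality. If $g\in\mathsf W_c$, then $g=1$, because $\Lambda_1$ and $\Lambda_C$ both lie in $D$. In general, (3.3) shows that $g$ preserves the class of $(j_x/\kappa-\frac12)_{x,k}$ modulo $\mathbb Z^I$. We check the groups for which $\mathsf W\neq\mathsf W_c$.

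- For unitary groups, the coordinates of this class differ on the two blocks $x=0,1$. So $g\in\mathsf W_c$.
- For $Sp(2n,\mathbb R)$, all coordinates are $-\frac14$. So $g$ changes no sign, and $g\in\mathsf W_c$.
- For orthogonal groups, $g$ preserves the blocks. So $g\in\mathsf W_c\cup\mathsf W_cg_0$, where $g_0$ changes the sign of the first coordinate of each block and preserves $D$. If $g\neq1$, then $g=g_0$, which means $\tau_1=\tau\otimes\det$ and $\tau_1'=\tau'\otimes\det$. This is impossible: one of $G$, $G'$ has odd degree, and its central element $-1$ acts by a scalar on the irreducible module.

Hence $g=1$, and the proof is complete. ∎

# Appendix. Archimedean zeta integrals for $GL(n)\times GL(n')$ ($n'=n-1,\,n$)

Let $\pi$ and $\pi'$ be irreducible generic representations of $GL(n,F)$ and $GL(n',F)$. We realize their Harish-Chandra modules in Whittaker models for opposite characters. For $n'=n$, we realize $\omega$ on the standard Schwartz functions on $F^n$, that is, on polynomials times the Gaussian.

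The zeta integrals are
$$Z(s,W,W')=\int W\begin{pmatrix}g&\\&1\end{pmatrix}W'(g)\,|\det g|_F^{s-1/2}\,dg\qquad(n'=n-1),$$
$$Z(s,W,W',f)=\int W(g)W'(g)\,f((0,\dots,0,1)g)\,|\det g|_F^{s}\,dg\qquad(n'=n).$$
They are taken over $GL(n',F)$ modulo its upper unipotent subgroup, and we extend them linearly to $\Pi$.

By Jacquet [Ja, §2, in particular Theorem 2.7], the quotient $Z(s,y)/L(s,\pi\times\pi')$ is entire for every $y\in\Pi$. It equals $1$ for some finite sum $y_0\in\Pi$ of pure tensors.

**Theorem A.** *Let $(\tau,\tau')$ be the pair of minimal types which minimizes $d$, and put $d=d(\tau,\tau')$. There is a constant $c_0\ne0$ such that*
$$Z(s,v_{\tau,\tau'})=c_0\,L(s,\pi\times\pi').$$
*For $y\in F_h\Pi$, the quotient $Z(s,y)/L(s,\pi\times\pi')$ is a polynomial of degree at most $h-d$, and it is zero if $h<d$. Moreover, $L(s,\pi\times\pi')$ is the zeta integral of a single $K$-finite pair $(W,W')$, or triple $(W,W',f)$.*

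*Proof.* For each $s$, the form $Z(s,\cdot)/L(s,\pi\times\pi')$ is a nonzero period for $\pi$ and $\pi'\otimes|\det|_F^{s-1/2}$. This twist changes neither the minimal types, nor the filtration, nor $\operatorname{gr}\Pi$.

By Theorem 3.1 (2), every $y\in F_h\Pi$ is a sum of the following:

- a multiple of $v_{\tau,\tau'}$, present only if $h=d$;
- vectors in nontrivial $K'$-types;
- vectors $Yy_1$ with $Y\in\mathfrak p'$ and $y_1\in F_{h-1}\Pi$;
- a vector of lower filtration degree.

The integral $Z(s,Yy_1)$ is a constant multiple of $(s-\frac12)Z(s,y_1)$. By induction on $h$, we obtain
$$Z(s,y)=P_y(s)\,Z(s,v_{\tau,\tau'})$$
with a polynomial $P_y$ of degree at most $h-d$.

For $y=y_0$, this shows that $1/P_{y_0}$ is entire. So $P_{y_0}$ is a nonzero constant, which proves the first two assertions.

Finally, write $v_{\tau,\tau'}$ as a sum of pure tensors in $F_d\Pi$. The zeta integral of each is a constant multiple of the $L$-factor, and at least one of these constants is nonzero. ∎

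## References

[AG] A. Aizenbud and D. Gourevitch, *Multiplicity one theorem for $(GL_{n+1}(\mathbb R),GL_n(\mathbb R))$*, Selecta Math. 15 (2009).

[CP] V. Chari and A. Pressley, *Weyl modules for classical and quantum affine algebras*, Represent. Theory 5 (2001).

[CT] D. Ciubotaru and P. Trapa, *Functors for unitary representations of classical real groups and affine Hecke algebras*, arXiv:0906.2378.

[GGP] W. T. Gan, B. Gross and D. Prasad, *Symplectic local root numbers, central critical $L$-values, and restriction problems in the representation theory of classical groups*, Astérisque 346 (2012).

[GP] B. Gross and D. Prasad, *Test vectors for linear forms*, Math. Ann. 291 (1991).

[HIM] M. Hirano, T. Ishii and T. Miyazaki, *Archimedean zeta integrals for $GL(3)\times GL(2)$*, Mem. Amer. Math. Soc. 278 (2022).

[Ho1] R. Howe, *Transcending classical invariant theory*, J. Amer. Math. Soc. 2 (1989).

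[Ho2] R. Howe, *Perspectives on invariant theory*, Israel Math. Conf. Proc. 8 (1995).

[Hu] P. Humphries, *Archimedean newform theory for $GL_n$*, J. Inst. Math. Jussieu 24 (2025).

[HJ] P. Humphries and Y. Jo, *Test vectors for archimedean period integrals*, arXiv:2112.06860.

[IM] T. Ishii and T. Miyazaki, *Calculus of archimedean Rankin–Selberg integrals with recurrence relations*, Represent. Theory 26 (2022).

[Ja] H. Jacquet, *Archimedean Rankin–Selberg integrals*, Contemp. Math. 489 (2009).

[KR] V. Kac and A. Raina, *Bombay lectures on highest weight representations of infinite dimensional Lie algebras*, World Scientific, 1987.

[KN] S. Khoroshkin and M. Nazarov, *Twisted Yangians and Mickelsson algebras II*, arXiv:0801.0519.

[KS] T. Kobayashi and B. Speh, *Symmetry breaking for representations of rank one orthogonal groups II*, Lecture Notes in Math. 2234, Springer, 2018.

[M] *Multiplicity one for Harish-Chandra modules and automatic continuity*, preprint, arXiv:2612.49099.

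[Po] A. Popa, *Whittaker newforms for Archimedean representations*, J. Number Theory 128 (2008).

[St1] E. Stade, *Mellin transforms of $GL(n,\mathbb R)$ Whittaker functions*, Amer. J. Math. 123 (2001).

[St2] E. Stade, *Archimedean $L$-factors on $GL(n)\times GL(n)$ and generalized Barnes integrals*, Israel J. Math. 127 (2002).

[Su] B. Sun, *The nonvanishing hypothesis at infinity for Rankin–Selberg convolutions*, J. Amer. Math. Soc. 30 (2017).

[SZ] B. Sun and C.-B. Zhu, *Multiplicity one theorems: the Archimedean case*, Ann. of Math. 175 (2012).

[Vo] D. Vogan, *The algebraic structure of the representation of semisimple Lie groups I*, Ann. of Math. 109 (1979).
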